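\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ch}{ch}

\title[Milnor--Wood inequalities in even dimensions]
{On the Toledo invariant and the signature of flat unitary bundles
over manifolds of even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove a Milnor--Wood inequality for flat Hermitian bundles over all closed
oriented manifolds of even dimension, with optimal exponential constant. If $M$
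has dimension $2m$, then the Toledo class $\tau$ of any representation
$\pi_1(M)\to\mathrm U(p,q)$ satisfies
\[
\bigl|\langle\tau^m,[M]\rangle\bigr|
\leq
3\sqrt{m+1}\,\Bigl(\frac{2pq}{p+q}\Bigr)^{m}\,b(M),
\]
where $b(M)$ is the middle $L^2$-Betti number of the maximal residually finite
cover of $M$. For every $m$ and every ratio $p:q$, complex ball quotients attain
this bound up to a factor $3(m+1)^{3/2}$. Thus the harmonic mean of $p$ and $q$
plays in high dimensions the role that $\min\{p,q\}$ plays for surfaces. We
obtain the analogous result for the first Pontryagin class of flat
$\mathrm O(p,q)$-bundles, and we bound the difference between the twisted and
untwisted signatures independently of $\max\{p,q\}$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The characteristic numbers of a flat bundle are limited by the topology of its
base. This was discovered by Milnor and Wood \cite{Milnor,Wood}, and over
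surfaces the limits are now known precisely. Let $\Sigma$ be a closed oriented
surface of positive genus. The Toledo invariant \cite{Toledo} of a
representation $\phi\colon\pi_1(\Sigma)\to\mathrm U(p,q)$ satisfies the sharp
inequality
\begin{equation}
\label{eq:classical}
|T(\Sigma,\phi)|\leq\min\{p,q\}\,|\chi(\Sigma)|
\end{equation}
of Domic and Toledo \cite{DomicToledo}, and the signature of the intersection
form with coefficients in $\phi$ equals $-2T(\Sigma,\phi)$.

Only the smaller of the two ranks appears in \eqref{eq:classical}. This reflects
a structural fact. If $p\leq q$ and $\chi(\Sigma)<0$, an extremal representation
is conjugate into $\mathrm U(p,p)\times\mathrm U(q-p)$ \cite{BIW}. Kim, Pansu
and Wan \cite{KPWValues} recently determined all possible signatures over
compact surfaces, including those with boundary. They showed that block-diagonal
representations already realize every value, so that nothing is gained by
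coupling the extra $q-p$ directions to the others.

It is natural to ask what becomes of these statements over a manifold of
dimension $2m$. Sharp inequalities are known when the base carries a special
geometry. This is the case for various locally symmetric manifolds
\cite{BCG,BucherGelander,GPT,KM17} and, for targets of rank at most two, for
varieties of general type \cite{KM10}. For an arbitrary base, Gromov
\cite[Section~8]{Gromov} used the signature theorem of Lusztig and Meyer
\cite{Lusztig,Meyer} to show that characteristic numbers of flat Hermitian
bundles give lower bounds for the number of critical points of a Morse function.
Manin, Tshishiku and Weinberger \cite{MTW} have developed this further. Our
purpose is to find the correct constant in such an inequality, as a function of
$p$ and $q$. It turns out not to be governed by $\min\{p,q\}$.

Throughout, $M$ is a closed, connected, oriented smooth manifold of dimension
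$2m\geq2$. The flat bundle of a representation
$\phi\colon\pi_1(M)\to\mathrm U(p,q)$ splits smoothly into a positive subbundle
$V$ and a negative subbundle $W$. The \emph{Toledo class} and the \emph{Toledo
invariant} of $\phi$ are
\[
\tau(\phi):=c_1(W)-c_1(V)\in H^2(M;\mathbb R),
\qquad
T(M,\phi):=\langle\tau(\phi)^m,[M]\rangle.
\]
We write $\sign(\phi)$ for the twisted signature, and $\sigma(M)$ for the
ordinary signature, which is zero when $m$ is odd. We denote by $b(M)$ the $m$-th
$L^2$-Betti number of the maximal residually finite cover of $M$. This is the
usual middle $L^2$-Betti number if $\pi_1(M)$ is residually finite. It equals
$|\chi(M)|$ for surfaces of positive genus and for locally symmetric manifolds of
noncompact type. Finally, put
\begin{equation}
\label{eq:harmonic-mean}
h(p,q):=\frac{2pq}{p+q},
\qquad\text{so that}\qquad
\min\{p,q\}\leq h(p,q)<2\min\{p,q\}.
\end{equation}

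We can now state the main result.

\begin{theorem}
\label{thm:main}
Let $m,p,q\geq1$.
\begin{enumerate}
\item For every $M$ of dimension $2m$ and every representation
$\phi\colon\pi_1(M)\to\mathrm U(p,q)$,
\begin{equation}
\label{eq:main-upper}
|T(M,\phi)|\leq3\sqrt{m+1}\;h(p,q)^m\,b(M).
\end{equation}
If $p=q$, the factor $3\sqrt{m+1}$ may be omitted.

\item Let $M$ be the quotient of the complex $m$-ball by a torsion-free
cocompact lattice of $\mathrm{SU}(1,m)$. There are an integer $n\geq1$ and a
representation $\phi\colon\pi_1(M)\to\mathrm U(np,nq)$ with
\begin{equation}
\label{eq:main-lower}
|T(M,\phi)|\geq\frac{1}{m+1}\,h(np,nq)^m\,b(M)>0.
\end{equation}

\item For every $M$ of dimension $2m$ and every representation
$\phi\colon\pi_1(M)\to\mathrm U(p,q)$,
\begin{equation}
\label{eq:main-signature}
\bigl|\sign(\phi)-(p-q)\sigma(M)\bigr|\leq5(m+1)^2\,h(p,q)\,b(M).
\end{equation}
\end{enumerate}
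\end{theorem}

No hypothesis is made on the geometry or the fundamental group of $M$ in (1) and
(3), and $\phi$ need not be reductive. To interpret (1) and (2), let $K_m(p,q)$
be the least number $K\geq0$ such that $|T(M,\phi)|\leq K^m b(M)$ for all $M$ of
dimension $2m$ and all $\phi$. By \eqref{eq:classical},
$K_1(p,q)=\min\{p,q\}$. The theorem gives instead
\begin{equation}
\label{eq:limit}
\lim_{m\to\infty}\;\sup_{n\geq1}\frac{K_m(np,nq)}{n}=\frac{2pq}{p+q}.
\end{equation}
One feature of the surface case therefore survives in all dimensions: the bounds
remain finite as $q\to\infty$ with $p$ fixed. The realization of all values by
block-diagonal representations does not survive.

\begin{corollary}
\label{cor:block}
Let $q>p\geq1$. For every $M$ and $n$, a representation $\psi$ of $\pi_1(M)$
into $\mathrm U(np,np)\times\mathrm U(nq-np)$ satisfies
$|T(M,\psi)|\leq(np)^m b(M)$. For the representation of
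Theorem~\ref{thm:main}(2), the number $|T(M,\phi)|$ is at least
\[
\frac1{m+1}\Bigl(\frac{2q}{p+q}\Bigr)^m
\]
times this bound.
\end{corollary}

The last factor grows exponentially with $m$. It exceeds $1$ already in
dimension four when $q\geq7p$.

The same constant governs flat orthogonal bundles, with quaternionic hyperbolic
manifolds in place of ball quotients.

\begin{theorem}
\label{thm:orthogonal}
Let $k,p,q\geq1$. For a representation $\phi$ into an indefinite orthogonal
group, let $p_1(\phi)$ be the first Pontryagin class of a maximal positive
subbundle of its flat bundle.
\begin{enumerate}
\item For every $M$ of dimension $4k$ and every
$\phi\colon\pi_1(M)\to\mathrm O(p,q)$,
\[
\bigl|\langle p_1(\phi)^k,[M]\rangle\bigr|
\leq3\sqrt{k+1}\,\Bigl(\frac{h(p,q)}4\Bigr)^k b(M).
\]
\item Let $k\geq3$, and let $M$ be the quotient of quaternionic hyperbolic
$k$-space by a torsion-free cocompact lattice of $\mathrm{Sp}(1,k)$. There are
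$n\geq1$ and $\phi\colon\pi_1(M)\to\mathrm O(np,nq)$ with
\[
\bigl|\langle p_1(\phi)^k,[M]\rangle\bigr|
\geq\frac1{k+1}\Bigl(1-\frac3{k+1}\Bigr)^k
\Bigl(\frac{h(np,nq)}4\Bigr)^k b(M)>0.
\]
\end{enumerate}
\end{theorem}

These results fall short of an exact list of values such as the one in
\cite{KPWValues}. The upper and lower bounds differ by a factor polynomial in
the dimension, and for $m=1$ the inequality \eqref{eq:main-upper} is weaker than
\eqref{eq:classical} unless $p=q$. In \eqref{eq:main-signature} the order of
growth in $p$ and $q$ is optimal, but we make no such claim for the dependence
on $m$; see Remark~\ref{rem:signature-optimal}.

The proof starts from the estimate $|\sign(\phi)|\leq(p+q)\,b(M)$. This is an
analogue of the signature inequality of \cite{KPWUnitary}. It follows readily
from L\"uck's approximation theorem \cite{Luck94} and the work of Boschheidgen
and Jaikin-Zapirain \cite{BJ}, and we claim no originality for it. As in
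\cite{Gromov}, further characteristic classes are reached by applying tensor
operations to the flat bundle. The new step is to treat all tensor powers at
once. Their normalized signatures define a bounded linear functional on
absolutely convergent power series, and this functional depends only on a finite
jet at the point $t=(q-p)/(q+p)$. We evaluate it on weighted powers of the
Blaschke factor vanishing at $t$, whose norms we bound uniformly in $t$. The
harmonic mean then arises from the identity
\[
(p+q)(1-t^2)=2h(p,q).
\]
The lower bounds come from exterior powers of the standard representations of
$\mathrm{SU}(1,m)$ and $\mathrm{Sp}(1,k)$. We note that the ratio $pq/(p+q)$
also occurs, for a different reason, in the Arakelov inequalities for variations
of Hodge structure of weight one \cite{VZ}.

Section~\ref{sec:background} collects the definitions and the results that we
quote. Section~\ref{sec:elementary} proves the starting estimate and settles the
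case $p=q$. Section~\ref{sec:unbalanced} states the general upper bound.
Section~\ref{sec:blaschke} contains the estimate for Blaschke factors, and
Section~\ref{sec:upper} deduces the upper bounds from it.
Section~\ref{sec:realization} constructs the examples.

\section{Background on signatures and Toledo classes}
\label{sec:background}

Let $\Gamma=\pi_1(M)$. A representation $\phi\colon\Gamma\to\mathrm U(p,q)$
defines a flat bundle $\mathcal E_\phi$ with a parallel Hermitian form $\Omega$.
We fix a smooth orthogonal splitting $\mathcal E_\phi=V\oplus W$, where $V$ is
positive definite of rank $p$ and $W$ is negative definite of rank $q$. Such
splittings form a contractible space, so the isomorphism classes of $V$ and $W$
depend only on $\phi$. All characteristic classes have real coefficients.

\subsection{The Toledo classes}

Write $\ch_j$ for the component of the Chern character in degree $2j$. For
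$j\geq1$, define
\[
\tau_j(\phi):=2^{j-1}\bigl(\ch_j(W)-\ch_j(V)\bigr)\in H^{2j}(M;\mathbb R).
\]
Thus $\tau_1(\phi)=\tau(\phi)$. The real Chern classes of a flat complex bundle
vanish, and hence
\begin{equation}
\label{eq:tau-V}
\tau_j(\phi)=-2^j\ch_j(V).
\end{equation}
We combine these classes into the \emph{normalized character}
\begin{equation}
\label{eq:f}
f_\phi:=\frac1{p+q}\sum_{j\geq0}2^j\ch_j(W-V)
=\frac{q-p}{q+p}+\frac2{p+q}\sum_{j\geq1}\tau_j(\phi).
\end{equation}

\subsection{The twisted signature}

The cup product and $\Omega$ define a nondegenerate sesquilinear form $Q_\phi$
on $H^m(M;\mathcal E_\phi)$. It is Hermitian for even $m$ and skew-Hermitian for
odd $m$. We define $\sign(\phi)$ to be the signature of $Q_\phi$ in the first
case and of $iQ_\phi$ in the second. In both cases,
\begin{equation}
\label{eq:trivial-bound}
|\sign(\phi)|\leq\dim H^m(M;\mathcal E_\phi).
\end{equation}

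Let $L(M)=1+\frac13p_1(M)+\cdots$ be the Hirzebruch class, and put
\[
\Lambda(x):=\langle L(M)\smile x,[M]\rangle,
\qquad x\in H^{\mathrm{even}}(M;\mathbb R).
\]
Then $\Lambda(1)=\sigma(M)$. The twisted signature theorem
\cite{Atiyah,Lusztig,Meyer} states that
\begin{equation}
\label{eq:signature-theorem}
\sign(\phi)=\epsilon_m\,\Lambda\Bigl(\sum_{j\geq0}2^j\ch_j(V-W)\Bigr)
=-\epsilon_m(p+q)\Lambda(f_\phi).
\end{equation}
Here $\epsilon_m=1$ for even $m$. For odd $m$, it is a sign depending only on
$m$ and on conventions. In particular, the twisted signature is multiplicative
under finite covers.

\subsection{The middle \texorpdfstring{$L^2$}{L2}-Betti number}

Let $\Gamma_\infty$ be the intersection of all subgroups of finite index in
$\Gamma$. We define $b(M)$ as the $m$-th $L^2$-Betti number of the corresponding
cover of $M$, with respect to its deck group $\Gamma/\Gamma_\infty$. L\"uck's
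approximation theorem, in the form of \cite[Theorem~13.3]{LuckBook}, says that
\begin{equation}
\label{eq:luck}
b(M)=\lim_{i\to\infty}\frac{b_m(M_i;\mathbb Q)}{[\Gamma:\Gamma_i]}
\end{equation}
for every decreasing sequence of normal subgroups $\Gamma_i$ of finite index
with intersection $\Gamma_\infty$. Here $M_i$ is the cover defined by
$\Gamma_i$. Since $\Gamma$ is finitely generated, such a sequence exists inside
any given subgroup of finite index.

If $M$ is locally symmetric of noncompact type, then $\Gamma$ is residually
finite, and the $L^2$-Betti numbers of $M$ vanish outside the middle degree
\cite{Borel85}. In that case
\begin{equation}
\label{eq:borel}
b(M)=|\chi(M)|.
\end{equation}

\section{The rank inequality and the balanced case}
\label{sec:elementary}

We first replace the right-hand side of \eqref{eq:trivial-bound} by a multiple
of $b(M)$. When $p=q$, a single tensor power then gives the bound for the Toledo
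invariant.

\subsection{Twisted cohomology of finite covers}

The next lemma is a weak form of the main result of \cite{BJ}. The idea of
reducing modulo a large prime is taken from that paper. We include the proof
because the one inequality that we need is short.

\begin{lemma}
\label{lem:covers}
Let $\phi\colon\Gamma\to\mathrm{GL}(r,\mathbb C)$ be a representation, and let
$\varepsilon>0$. There is a finite cover $M'\to M$, of some degree $d$, such that
\[
\dim H^m(M';\mathcal E_\phi)\leq rd\,\bigl(b(M)+\varepsilon\bigr).
\]
\end{lemma}

\begin{proof}
Fix a triangulation of $M$, and let $s$ be its total number of simplices. Choose
an integer $\ell_0\geq2$ with $s\log(m+2)/\log\ell_0\leq\varepsilon/2$.

\smallskip
\noindent\emph{Step 1: reduction to a finite field.}
Let $R\subset\mathbb C$ be the ring generated by $1/\ell_0!$ and by the entries
of the matrices $\phi(\gamma)^{\pm1}$, for $\gamma$ in a finite generating set
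of $\Gamma$. Then $\phi(\Gamma)\subset\mathrm{GL}(r,R)$. Let $\mathbb F$ be the
quotient of $R$ by a maximal ideal. A field that is finitely generated as a ring
is finite. Its characteristic $\ell$ exceeds $\ell_0$, because $\ell_0!$ is a
unit of $R$.

By \eqref{eq:luck}, there is a finite cover $M'$, of degree $d$, on which the
reduction $\Gamma\to\mathrm{GL}(r,\mathbb F)$ of $\phi$ becomes trivial, and for
which
\begin{equation}
\label{eq:cover-1}
b_m(M';\mathbb Q)\leq d\,\bigl(b(M)+\varepsilon/2\bigr).
\end{equation}
The simplicial cochains of $M'$ with coefficients in the local system $R^r$ form
a complex of finitely generated free $R$-modules. The rank of a matrix over $R$
can only drop on passing from $\mathbb C$ to $\mathbb F$. Therefore
\begin{equation}
\label{eq:cover-2}
\dim H^m(M';\mathcal E_\phi)\leq\dim_{\mathbb F}H^m(M';\mathbb F^r)
=r\,b_m(M';\mathbb F_\ell).
\end{equation}

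\smallskip
\noindent\emph{Step 2: comparison of Betti numbers.}
Let $A$ be the matrix of one of the integral boundary maps $\partial_m$ and
$\partial_{m+1}$ of $M'$. Let $\rho$ and $\rho_\ell$ be its ranks over
$\mathbb Q$ and $\mathbb F_\ell$, so that $\rho_\ell\leq\rho\leq sd$. Choose a
nonsingular $\rho\times\rho$ submatrix $A'$. Each column of $A'$ has at most
$m+2$ nonzero entries, all equal to $\pm1$. Hadamard's inequality gives
$|\det A'|\leq(m+2)^{\rho/2}$. On the other hand, $A'$ has rank at most
$\rho_\ell$ modulo $\ell$, so its Smith normal form shows that
$\ell^{\rho-\rho_\ell}$ divides $\det A'$. Hence
\[
\rho-\rho_\ell\leq\frac{sd\log(m+2)}{2\log\ell}\leq\frac{d\varepsilon}4.
\]
Adding the contributions of the two boundary maps, we obtain
\[
b_m(M';\mathbb F_\ell)\leq b_m(M';\mathbb Q)+d\varepsilon/2.
\]
Together with \eqref{eq:cover-1} and \eqref{eq:cover-2}, this proves the lemma.
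\end{proof}

\begin{proposition}
\label{prop:rank}
Every representation $\phi\colon\Gamma\to\mathrm U(p,q)$ satisfies
\[
|\sign(\phi)|\leq(p+q)\,b(M).
\]
\end{proposition}

\begin{proof}
On the cover $M'$ of Lemma~\ref{lem:covers}, the twisted signature is
$d\sign(\phi)$. Apply \eqref{eq:trivial-bound} to $M'$, divide by $d$, and let
$\varepsilon$ tend to zero.
\end{proof}

\subsection{Tensor powers}

\begin{corollary}
\label{cor:powers}
For every $\phi\colon\Gamma\to\mathrm U(p,q)$ and every integer $j\geq0$,
\begin{equation}
\label{eq:powers}
|\Lambda(f_\phi^{\,j})|\leq b(M).
\end{equation}
\end{corollary}

\begin{proof}
The tensor product of two flat Hermitian bundles $V_1\oplus W_1$ and
$V_2\oplus W_2$ is a flat Hermitian bundle. Its positive part is
$(V_1\otimes V_2)\oplus(W_1\otimes W_2)$, and its negative part is
$(V_1\otimes W_2)\oplus(W_1\otimes V_2)$. Their difference in $K$-theory is
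$(V_1-W_1)(V_2-W_2)$. The map $\sum_i2^i\ch_i$ is a ring homomorphism, so
\eqref{eq:signature-theorem} gives
\[
|\sign(\phi^{\otimes j})|=(p+q)^j\,|\Lambda(f_\phi^{\,j})|.
\]
Since $\phi^{\otimes j}$ has rank $(p+q)^j$, the claim follows from
Proposition~\ref{prop:rank}.
\end{proof}

\subsection{The balanced case}

\begin{proposition}
\label{prop:balanced}
If $q\geq p\geq1$ and $\phi$ takes values in
$\mathrm U(p,p)\times\mathrm U(q-p)$, then $|T(M,\phi)|\leq p^m\,b(M)$.
\end{proposition}

\begin{proof}
The definite summand is flat and does not contribute to the Toledo class. We may
therefore assume that $q=p$. By \eqref{eq:f}, $f_\phi$ equals $\tau(\phi)/p$
plus terms of higher degree. Hence $f_\phi^{\,m}=\tau(\phi)^m/p^m$, and
\eqref{eq:powers} applies with $j=m$.
\end{proof}

As $h(p,p)=p$, this proves the last sentence of Theorem~\ref{thm:main}(1).

\section{The unbalanced case}
\label{sec:unbalanced}

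When $p\neq q$, the normalized character has a nonzero constant term. Each of
the numbers $\Lambda(f_\phi^{\,j})$ then mixes the Toledo invariant with other
characteristic numbers of $\phi$ and of $M$. These have to be eliminated without
losing an exponential factor. The result is as follows.

\begin{theorem}
\label{thm:general}
Let $p,q\geq1$, let $\phi\colon\Gamma\to\mathrm U(p,q)$, and put $h=h(p,q)$.
\begin{enumerate}
\item Suppose that $m=dk$ with $d,k\geq1$, and that $\tau_j(\phi)=0$ for
$1\leq j<d$. Then
\[
\bigl|\langle\tau_d(\phi)^k,[M]\rangle\bigr|\leq3\sqrt{k+1}\;h^k\,b(M).
\]
\item One has $|\sign(\phi)-(p-q)\sigma(M)|\leq5(m+1)^2\,h\,b(M)$.
\end{enumerate}
\end{theorem}

Part (1) with $d=1$ is \eqref{eq:main-upper}, and part (2) is
\eqref{eq:main-signature}. Theorem~\ref{thm:orthogonal}(1) is the case $d=2$ of
part (1). Indeed, for the complexification of a representation $\phi$ into
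$\mathrm O(p,q)$, formula \eqref{eq:tau-V} gives $\tau_1=0$ and
$\tau_2=-4p_1(\phi)$.

Changing the sign of $\Omega$ exchanges $p$ and $q$ and preserves both
assertions. We therefore assume that $q\geq p$, and set
\begin{equation}
\label{eq:t}
t:=\frac{q-p}{q+p}\in[0,1),
\qquad\text{so that}\qquad
(p+q)(1-t^2)=2h.
\end{equation}
The proof has two stages. We first construct power series that vanish to a
prescribed order at $t$ and have small coefficient sums. We then use their
coefficients to form linear combinations of the inequalities \eqref{eq:powers}.

\section{Powers of a Blaschke factor}
\label{sec:blaschke}

Let $\mathcal A$ be the algebra of functions $g(z)=\sum_{i\geq0}a_iz^i$ with
real coefficients that are holomorphic near the closed unit disc. Put
\[
\|g\|_1:=\sum_i|a_i|,
\qquad
\|g\|_2:=\Bigl(\sum_ia_i^2\Bigr)^{1/2},
\qquad
Dg:=zg'+\tfrac12g.
\]
We recall Carlson's inequality \cite{Carlson}, in the form due to Landau.

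\begin{lemma}
\label{lem:carlson}
Every $g\in\mathcal A$ satisfies $\|g\|_1^2\leq\pi\,\|g\|_2\,\|Dg\|_2$.
\end{lemma}

\begin{proof}
Assume that $g\neq0$. For $\lambda>0$, the Cauchy--Schwarz inequality gives
\[
\|g\|_1^2\leq
\Bigl(\sum_{i\geq0}\frac{\lambda}{\lambda^2+(i+\frac12)^2}\Bigr)
\Bigl(\lambda\|g\|_2^2+\lambda^{-1}\|Dg\|_2^2\Bigr).
\]
The first factor equals $\frac\pi2\tanh(\pi\lambda)$, which is less than
$\frac\pi2$. Take $\lambda=\|Dg\|_2/\|g\|_2$.
\end{proof}

For $t\in[0,1)$ and $j\geq0$, define elements of $\mathcal A$ by
\begin{equation}
\label{eq:gj}
B(z):=\frac{z-t}{1-tz},
\qquad
g_j:=(1+tB)B^j=\frac{1-t^2}{1-tz}\,B^j.
\end{equation}
Up to normalization, the $g_j$ are the classical discrete Laguerre functions.
For fixed $t>0$, it is well known that $\|B^j\|_1$ grows like $\sqrt j$
\cite{Kahane}. The weight $1+tB$ is inserted to obtain an estimate that is
uniform as $t\to1$, that is, as $q/p\to\infty$.

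\begin{lemma}
\label{lem:laguerre}
The functions $g_j$ are pairwise orthogonal for $\|\cdot\|_2$, and
$\|g_j\|_2^2=1-t^2$. Moreover, with $g_{-1}:=0$,
\begin{equation}
\label{eq:three-term}
(1-t^2)\,Dg_j
=tj\,g_{j-1}+(1+t^2)\bigl(j+\tfrac12\bigr)g_j+t(j+1)\,g_{j+1}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|B|=1$ on the unit circle. For $j\geq i$, Parseval's identity and the
Poisson formula give
\[
\langle g_j,g_i\rangle
=\frac{1-t^2}{2\pi}\int_0^{2\pi}
\frac{1-t^2}{|1-te^{\sqrt{-1}\theta}|^2}\,
B(e^{\sqrt{-1}\theta})^{j-i}\,d\theta
=(1-t^2)\,B^{j-i}(t).
\]
Since $B(t)=0$, this proves the first assertion.

For the second, use $B$ as a coordinate. One has
\[
z=\frac{B+t}{1+tB},
\qquad
\frac{dB}{dz}=\frac{(1+tB)^2}{1-t^2},
\qquad
\frac{dg_j}{dB}=jB^{j-1}+t(j+1)B^j.
\]
Consequently,
\begin{align*}
(1-t^2)\,zg_j'
&=(1+tB)(B+t)\bigl(jB^{j-1}+t(j+1)B^j\bigr)\\
&=tj\,g_{j-1}+\bigl(j+t^2(j+1)\bigr)g_j+t(j+1)\,g_{j+1}.
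\end{align*}
Adding $\frac12(1-t^2)g_j$ to both sides yields \eqref{eq:three-term}.
\end{proof}

\begin{proposition}
\label{prop:wiener}
For every $t\in[0,1)$, every $k\geq0$, and all real numbers $c_0,\ldots,c_k$,
\[
\|g_k\|_1\leq3\sqrt{k+1},
\qquad
\Bigl\|\sum_{j=0}^kc_jg_j\Bigr\|_1^2\leq4\pi(k+1)\sum_{j=0}^kc_j^2.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:laguerre},
\[
\|Dg_k\|_2^2\leq\frac{k^2+(2k+1)^2+(k+1)^2}{1-t^2}\leq\frac{6(k+1)^2}{1-t^2}.
\]
The factors $1-t^2$ cancel in Lemma~\ref{lem:carlson}, which gives
\[
\|g_k\|_1^2\leq\pi\sqrt6\,(k+1)\leq9(k+1).
\]

Now let $g=\sum_jc_jg_j$ and $|c|^2=\sum_jc_j^2$. Then
$\|g\|_2=\sqrt{1-t^2}\,|c|$. For $j\leq k$, the three coefficients in
\eqref{eq:three-term} are at most $k$, $2k+1$ and $k+1$. The triangle inequality
therefore gives
\[
\|Dg\|_2\leq\frac{4(k+1)\,|c|}{\sqrt{1-t^2}},
\]
and Lemma~\ref{lem:carlson} applies again.
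\end{proof}

\section{From tensor powers to the upper bounds}
\label{sec:upper}

Write $f=f_\phi=t+\nu$. By \eqref{eq:f}, the class $\nu$ has no component of
degree zero, so $\nu^{m+1}=0$. For $g\in\mathcal A$, define
\[
g(f):=\sum_{i=0}^m\frac{g^{(i)}(t)}{i!}\,\nu^i\in H^{\mathrm{even}}(M;\mathbb R).
\]
The map $g\mapsto g(f)$ is a homomorphism of algebras that sends $z$ to $f$.

\begin{lemma}
\label{lem:functional}
Every $g\in\mathcal A$ satisfies $|\Lambda(g(f))|\leq\|g\|_1\,b(M)$.
\end{lemma}

\begin{proof}
Let $g=\sum_ja_jz^j$. Since $|t|<1$, this series can be differentiated term by
term at $t$. Thus $g(f)=\sum_ja_jf^j$, where the series converges in the
finite-dimensional space $H^{\mathrm{even}}(M;\mathbb R)$. Now apply
\eqref{eq:powers} to each term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\emph{Step 1: powers of the Toledo classes.}
Under the hypothesis of (1), formula \eqref{eq:f} shows that $\nu$ equals
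$2\tau_d(\phi)/(p+q)$ plus terms of degree greater than $2d$. Using
\eqref{eq:t}, we find
\[
B(f)=\frac{\nu}{1-t^2-t\nu}
=\frac{\tau_d(\phi)}h+(\text{terms of degree}>2d).
\]
Since $2dk=\dim M$, only the leading term survives in $g_k(f)$:
\[
g_k(f)=\bigl(1+tB(f)\bigr)B(f)^k=\frac{\tau_d(\phi)^k}{h^k}.
\]
This class has top degree, so
$\Lambda(g_k(f))=h^{-k}\langle\tau_d(\phi)^k,[M]\rangle$. Part (1) now follows
from Lemma~\ref{lem:functional} and Proposition~\ref{prop:wiener}.

\smallskip
\noindent\emph{Step 2: the signature.}
Recall that $\Lambda(1)=\sigma(M)$, that $\epsilon_m=1$ for even $m$, and that
$\sigma(M)=0$ for odd $m$. Hence \eqref{eq:signature-theorem} gives
\begin{equation}
\label{eq:defect}
|\sign(\phi)-(p-q)\sigma(M)|=(p+q)\,|\Lambda(\nu)|.
\end{equation}
In $\mathcal A$ we have
\[
z-t=(1-t^2)\,(1+tB)\,\frac{B}{(1+tB)^2}.
\]
We evaluate this identity at $f$ and expand the last factor in powers of $B(f)$.
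Since $B(f)^{m+1}=0$, the result is
\[
\nu=(1-t^2)\,g(f),
\qquad
g:=\sum_{j=1}^mj(-t)^{j-1}g_j.
\]
We have $\sum_{j\leq m}j^2\leq(m+1)^3/3$. Proposition~\ref{prop:wiener} therefore
gives
\[
\|g\|_1\leq\sqrt{4\pi/3}\,(m+1)^2\leq\tfrac52(m+1)^2.
\]
By \eqref{eq:t} and Lemma~\ref{lem:functional}, the right-hand side of
\eqref{eq:defect} is at most $2h\,\|g\|_1\,b(M)$. This proves (2).
\end{proof}

\begin{remark}
\label{rem:morse}
By \eqref{eq:luck} and the Morse inequalities on the covers $M_i$, every Morse
function on $M$ has at least $b(M)$ critical points of index $m$. Suppose that
$F\colon M\to N$ is a map between closed oriented $2m$-manifolds, and that
$\phi\colon\pi_1(N)\to\mathrm U(p,q)$. Applying \eqref{eq:main-upper} to the
pullback of $\phi$ shows that the number of these critical points is at least
\[
\frac{|\deg F|\;|T(N,\phi)|}{3\sqrt{m+1}\;h(p,q)^m}.
\]
This is an explicit form, for the Toledo class, of the lower bounds in
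\cite{Gromov,MTW}.
\end{remark}

\section{Realization of large values}
\label{sec:realization}

It remains to prove the lower bounds. We compute the characteristic classes of
the exterior powers of the standard representation. We then mix two consecutive
exterior powers to obtain a prescribed ratio $p:q$. Torsion-free cocompact
lattices exist in all the groups considered \cite{Borel63}.

\subsection{Complex ball quotients}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Put $N=m+1$. The inclusion $\Gamma\subset\mathrm{SU}(1,m)$ defines a flat
Hermitian bundle $\mathcal E=\mathcal L\oplus W_0$, where $\mathcal L$ is the
tautological positive line bundle. Let $x_0=c_1(\mathcal L)$, so that
$c_1(W_0)=-x_0$. The class $x_0$ is a nonzero multiple of the K\"ahler class.
The holomorphic tangent bundle is $\operatorname{Hom}(\mathcal L,W_0)$, and its
sum with a trivial line bundle is $\mathcal L^{-1}\otimes\mathcal E$. Its total
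Chern class is therefore $(1-x_0)^N$. By \eqref{eq:borel},
\begin{equation}
\label{eq:ball-volume}
|\langle x_0^m,[M]\rangle|=\frac{|\chi(M)|}{m+1}=\frac{b(M)}{m+1}>0.
\end{equation}

\smallskip
\noindent\emph{Step 1: exterior powers.}
For $0\leq j\leq N$, equip $\mathcal E_j:=\bigwedge^j\mathcal E$ with
$(-1)^{j-1}$ times the induced Hermitian form. Its positive part is
$V_j=\mathcal L\otimes\bigwedge^{j-1}W_0$, and its negative part is
$\bigwedge^jW_0$. Let $r_j=\binom Nj$ be its rank. Then
\begin{equation}
\label{eq:exterior}
\operatorname{rk}V_j=\frac jN\,r_j,
\qquad
c_1(V_j)=\Bigl[\binom m{j-1}-\binom{m-1}{j-2}\Bigr]x_0
=\frac{j(N-j)}{Nm}\,r_j\,x_0.
\end{equation}

\smallskip
\noindent\emph{Step 2: mixing.}
Let $x=Np/(p+q)\in(0,N)$, and write $x=j+s$ with $j$ an integer and $0\leq s<1$.
Put $n=r_jr_{j+1}$ and $R=n(p+q)$. Both $Rs$ and $R(1-s)$ are integer multiples
of $n$. Let $\phi$ be the holonomy of the orthogonal sum of $R(1-s)/r_j$ copies
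of $\mathcal E_j$ and $Rs/r_{j+1}$ copies of $\mathcal E_{j+1}$. This sum has
rank $R$, and its positive part has rank $Rx/N=np$. Thus $\phi$ takes values in
$\mathrm U(np,nq)$.

By \eqref{eq:tau-V} and \eqref{eq:exterior}, we have $\tau(\phi)=-c\,x_0$, where
\begin{align*}
c&=\frac{2R}{Nm}\bigl[(1-s)\,j(N-j)+s\,(j+1)(N-j-1)\bigr]\\
&=\frac{2R}{Nm}\bigl[x(N-x)-s(1-s)\bigr].
\end{align*}
The function $uv/(u+v)$ is nondecreasing in each of its nonnegative variables.
Since $x\geq s$ and $N-x\geq1-s$, it follows that $x(N-x)/N\geq s(1-s)$. Hence
\[
c\geq\frac{2R}{Nm}\cdot\frac mN\,x(N-x)=\frac{2R\,pq}{(p+q)^2}=h(np,nq).
\]
Raising this to the power $m$ and using \eqref{eq:ball-volume} proves
\eqref{eq:main-lower}.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. Corollary~\ref{cor:block}
follows from \eqref{eq:main-lower} and Proposition~\ref{prop:balanced}, because
$h(np,nq)=np\cdot2q/(p+q)$.

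\subsection{Quaternionic hyperbolic manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:orthogonal}(2)]
The first Pontryagin classes of the positive and negative parts of a flat bundle
are opposite, so we may assume that $p\leq q$. The inclusion
$\Gamma\subset\mathrm{Sp}(1,k)\subset\mathrm U(2,2k)$ defines a flat Hermitian
bundle $\mathcal E=H\oplus W_0$, where $H$ is the tautological quaternionic line
bundle. Both summands have vanishing first Chern class. Let
$u=\ch_2(H)=-c_2(H)$, so that $\ch_2(W_0)=-u$.

On the compact dual $\mathbb HP^k$, the corresponding class generates the
integral cohomology ring, and the Euler characteristic is $k+1$. By Hirzebruch's
proportionality principle \cite{KobayashiOno}, the characteristic numbers of
homogeneous bundles on $M$ are a fixed nonzero multiple of those on
$\mathbb HP^k$. With \eqref{eq:borel}, this gives
\begin{equation}
\label{eq:quaternionic-volume}
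|\langle u^k,[M]\rangle|=\frac{b(M)}{k+1}>0.
\end{equation}

\smallskip
\noindent\emph{Step 1: exterior powers.}
For $0\leq j\leq k+1$, equip $\mathcal E_j=\bigwedge^j\mathcal E$ with
$(-1)^{j-1}$ times the induced form. It has rank $r_j=\binom{2k+2}j$. Its positive
part $V_j=H\otimes\bigwedge^{j-1}W_0$ has rank $\theta_jr_j$, where
\[
\theta_j=\frac{j(2k+2-j)}{(k+1)(2k+1)}.
\]
These numbers satisfy
\[
\theta_0=0,
\qquad
\theta_{k+1}>\tfrac12,
\qquad
0<\theta_{j+1}-\theta_j\leq\frac1{k+1}\quad(0\leq j\leq k).
\]
Since $c_1(W_0)=0$, the splitting principle gives
$\ch_2(\bigwedge^iW_0)=\binom{2k-2}{i-1}\ch_2(W_0)$. For $j\geq1$, it follows that
\[
4\ch_2(V_j)=4\Bigl[\binom{2k}{j-1}-2\binom{2k-2}{j-2}\Bigr]u
=2r_j\,\theta_j(1-\theta_j')\,u,
\]
where
\[
\theta_j'=\frac{y_j}{k(2k-1)},
\qquad
y_j=(j-1)(2k+1-j)\in[0,k^2].
\]
The numerator of $\theta_j$ is $y_j+2k+1$. Thus $\theta_j'-\theta_j$ is an
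increasing function of $y_j$, and
\[
\theta_j'-\theta_j\leq\frac k{2k-1}-\frac{k+1}{2k+1}=\frac1{4k^2-1}.
\]
Including the trivial case $j=0$, we conclude that
\begin{equation}
\label{eq:gamma}
4\ch_2(V_j)=2r_j\gamma_j\,u,
\qquad
\gamma_j\geq\theta_j(1-\theta_j)-\frac{\theta_j}{4k^2-1}.
\end{equation}

\smallskip
\noindent\emph{Step 2: mixing.}
Let $\theta=p/(p+q)\leq\frac12$. Write $\theta=(1-s)\theta_j+s\theta_{j+1}$ with
$0\leq j\leq k$ and $s\in[0,1]$ rational. Choose $n'\geq1$ so that, for
$R=n'(p+q)$, the numbers $R(1-s)/r_j$ and $Rs/r_{j+1}$ are integers. The
orthogonal sum of that many copies of $\mathcal E_j$ and $\mathcal E_{j+1}$,
respectively, has type $(n'p,n'q)$. Its positive part $V$ satisfies
$4\ch_2(V)=c\,u$, where $c=2R\,[(1-s)\gamma_j+s\gamma_{j+1}]$. Observe that
\begin{align*}
(1-s)\theta_j(1-\theta_j)+s\,\theta_{j+1}(1-\theta_{j+1})
&=\theta(1-\theta)-(\theta-\theta_j)(\theta_{j+1}-\theta)\\
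&\geq\theta(1-\theta)-\frac\theta{k+1}.
\end{align*}
We also have $1-\theta\geq\frac12$ and $2/(4k^2-1)\leq1/(k+1)$. Hence
\eqref{eq:gamma} yields
\[
c\geq2R\,\theta(1-\theta)\Bigl(1-\frac3{k+1}\Bigr)
=h(n'p,n'q)\Bigl(1-\frac3{k+1}\Bigr).
\]

Finally, forget the complex structure. This gives a representation $\phi$ into
$\mathrm O(np,nq)$, with $n=2n'$, for which $p_1(\phi)=2\ch_2(V)=\frac12c\,u$.
Since $h(np,nq)=2h(n'p,n'q)$, the claim follows from
\eqref{eq:quaternionic-volume}.
\end{proof}

\begin{remark}
\label{rem:signature-optimal}
The linear growth in $\min\{p,q\}$ of the bound \eqref{eq:main-signature} cannot
be improved. Let $M$ be a product of $m$ closed hyperbolic surfaces $\Sigma_i$.
Choose Fuchsian representations
$\phi_i\colon\pi_1(\Sigma_i)\to\mathrm{SU}(1,1)$, so that
$|T(\Sigma_i,\phi_i)|=|\chi(\Sigma_i)|$. Their exterior tensor product has type
$(2^{m-1},2^{m-1})$, and \eqref{eq:signature-theorem} shows that its signature is
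$\pm2^m\chi(M)$. We may take direct sums and add a trivial definite summand,
which contributes nothing because $\sigma(M)=0$. This gives representations with
\[
|\sign(\phi)-(p-q)\sigma(M)|=2\min\{p,q\}\,b(M)
\]
whenever $2^{m-1}$ divides $\min\{p,q\}$. We do not know whether
$2\min\{p,q\}\,b(M)$ is an upper bound for all $M$ and $\phi$, as it is for
surfaces.
\end{remark}

\end{document}
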